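\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\E{\mathbb E}
\def\Ac{\mathcal A}\def\Dc{\mathcal D}\def\Ec{\mathcal E}\def\Fc{\mathcal F}
\def\Hc{\mathcal H}\def\Kc{\mathcal K}\def\Lc{\mathcal L}\def\Mc{\mathcal M}
\def\Qc{\mathcal Q}\def\Sc{\mathcal S}\def\Tc{\mathcal T}
\def\bT{\mathbf T}\def\bG{\mathbf G}
\def\tr{\operatorname{tr}}\def\Re{\operatorname{Re}}\def\Odd{\operatorname{Odd}}

\title{Fast Scrambling in the Sachdev--Ye--Kitaev Model:\\ Lyapunov Exponent and Scrambling Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Sachdev--Ye--Kitaev model is a fast scrambler at infinite temperature. For $N$ fermions and any fixed even interaction order $q\ge4$, the mean size of a fermion at time $t$ is asymptotic to $\kappa e^{\lambda t}$ in the whole range $1\ll e^{\lambda t}\ll N$, where $\lambda>0$ is the exponent predicted by the ladder equation. For a typical realization of the couplings, the out-of-time-order correlator therefore reaches a fixed small positive value at time $\lambda^{-1}\log N+O(1)$. Earlier rigorous results bound this time from below only. The proof adapts the counting method for mean-field limits, and compares the dynamics with its limit on the pendant trees of an interaction hypergraph.
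\end{abstract}

\section{Introduction}

This paper determines the time that a basic model of quantum chaos needs to spread one degree of freedom over a macroscopic part of the system. Fix an even integer $q\ge4$. For $N>q$ even, let $\psi_1,\dots,\psi_N$ be self-adjoint matrices with $\{\psi_i,\psi_j\}=2\delta_{ij}$. For $I=\{i_1<\dots<i_q\}$ put $\Psi_I:=i^{q/2}\psi_{i_1}\cdots\psi_{i_q}$. The Sachdev--Ye--Kitaev (SYK) Hamiltonian \cite{SY,Kit} is
\begin{equation*}
H_N:=\frac1{2\sqrt d}\sum_{|I|=q}g_I\Psi_I,\qquad d:=\binom{N-1}{q-1},
\end{equation*}
where the $g_I$ are independent standard Gaussian variables. With $\psi_1(t):=e^{itH_N}\psi_1e^{-itH_N}$ and $\tr$ the normalized trace, define
\begin{equation*}
C_N(t):=\frac14\sum_{j=1}^N\tr\big(\{\psi_1(t),\psi_j\}^2\big).
\end{equation*}
This is the mean number of fermions in the expansion of $\psi_1(t)$, called its size. The ratio $C_N(t)/N\in[0,1]$ is the out-of-time-order correlator at infinite temperature, and the scrambling time is the time at which it becomes of order one.

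Following Hayden and Preskill \cite{HP}, Sekino and Susskind \cite{SS} conjectured that few-body Hamiltonians need a time of order $\log N$ to scramble, and that some of them attain this bound. The SYK model is the standard candidate. Kitaev \cite{Kit} and Maldacena and Stanford \cite{MS} summed the ladder diagrams that give the first order in $1/N$. Their computation predicts
\begin{equation}\label{eq:prediction}
C_N(t)\simeq\kappa e^{\lambda t}\quad\text{until}\quad t\simeq\lambda^{-1}\log N .
\end{equation}
Roberts, Stanford and Streicher \cite{RSS} described the limit $N=\infty$ at infinite temperature as a quantum walk on a graph of trees. The distribution of the size and the higher orders in $e^{\lambda t}/N$ have been studied by non-rigorous methods in \cite{QS,GKZ}; see also \cite{Par}.

The rigorous results that we know for this model go in one direction. Chen and Lucas \cite{CL} bounded the growth of operators by graph expansions. Lucas \cite{Luc} proved, for couplings with random signs, a non-perturbative exponential upper bound on the size. It gives a lower bound $c\log N$ on the scrambling time, with a constant that is not sharp. Recent estimates on the degree of evolved Majorana polynomials, such as \cite{FFF}, are upper bounds as well. In the other direction, the examples of \cite{LSHOH} are a Brownian circuit, whose couplings are resampled at every instant, and an Ising model with commuting terms on a graph of growing degree.

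Our starting point is the counting argument by which de Bouard, Guo and H\'erouard \cite{dBGH}, following \cite{Pic,KP,Kol}, derive the mean-field Belavkin equation. One counts the particles that have left the mean-field ansatz. In the derivative of this count, the terms reproduced by the limiting dynamics cancel, and the others are closed by Gronwall's lemma. The $N$-body state never has to be approximated in norm. The same argument has been applied to lattice sites in \cite{FPP}. It is natural here because the size is itself a counting operator of this kind.

A Gronwall bound of the form $e^{Ct}/N$ justifies \eqref{eq:prediction} only up to a small multiple of $\log N$. Two obstacles then appear. The fermion labels in a tree start to collide when its size is of order $\sqrt N$. Moreover, the error in each moment of the size involves a higher moment.

The aim of this paper is to prove \eqref{eq:prediction} on the whole time interval. We expand $\psi_1(t)$ over hypergraphs, and count both their edges and their departures from the tree structure. The rate of growth is read from the small pendant trees, which follow the limiting dynamics as long as the size is a small fraction of $N$. This is an operator version of the use of fringe subtrees for random trees \cite{Ald}. We apply the crude Gronwall bounds only on a window preceding the current time. A spectral gap of the ladder equation then makes the errors integrable in time, as in the convergence of normalized branching processes \cite{KS}. To our knowledge, this gives the first upper bound on the scrambling time of the SYK model, and the first sharp lower bound.

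\section{Preliminaries and main results}

Throughout, $C$ and $c$ are positive constants that depend only on $q$, and $C_p$ may also depend on $p$. Scalar products are linear in the second variable.

The ordered products $\psi_\Lambda$, $\Lambda\subset\{1,\dots,N\}$, form an orthonormal basis of the Clifford algebra for the norm $\|X\|_2^2=\tr X^*X$. Let $p_j$ be the orthogonal projector on the span of the $\psi_\Lambda$ with $j\notin\Lambda$. The size operator is
\begin{equation*}
\Sc:=\sum_{j=1}^N(1-p_j),\qquad \Sc\psi_\Lambda=|\Lambda|\psi_\Lambda .
\end{equation*}
For $|\Lambda|$ odd, $\{\psi_\Lambda,\psi_j\}$ equals $2\psi_j\psi_\Lambda$ if $j\in\Lambda$ and vanishes otherwise. Hence $C_N(t)=\|\Sc^{1/2}\psi_1(t)\|_2^2$. We set $s_N(t):=\E\,C_N(t)$.

The mean-field equation of the model is the Schwinger--Dyson equation
\begin{equation}\label{eq:SD}
G'(t)=-\int_0^tG(t-s)^{q-1}G(s)\,ds,\qquad G(0)=1 .
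\end{equation}
We extend a bounded real solution $G$ to an even function, and write $\hat G(z):=\int_0^\infty e^{-zt}G(t)\,dt$. For $\Re z>0$, the ladder operator on $L^2(\R)$ is
\begin{equation}\label{eq:Kz}
K_z:=v\,\mu_z(-i\partial)\,v,\qquad v:=\sqrt{(q-1)G^{q-2}},\qquad \mu_z(\omega):=\hat G(\tfrac z2+i\omega)\,\hat G(\tfrac z2-i\omega).
\end{equation}
This is a symmetrized form of the retarded kernel of \cite{Kit,MS}. Our first result defines the Lyapunov exponent.

\begin{theorem}\label{thm:mf}
Equation \eqref{eq:SD} has a unique solution $G\in C^1([0,\infty))$. It is real, bounded by $1$, and tends to $0$ at infinity. There is exactly one $\lambda>0$ such that $\|K_\lambda\|=1$, and
\begin{equation*}
\lambda_-:=(q-2)\sqrt{\frac2{q-1}}\ \le\ \lambda\ \le\ \sqrt{2(q-2)}=:\lambda_+ .
\end{equation*}
\end{theorem}

The main result states that this exponent governs the finite system until the size is macroscopic.

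\begin{theorem}\label{thm:growth}
There is $\kappa>0$, depending only on $q$, such that for all $N$ and all $t\ge0$,
\begin{align}
\E\,\|\Sc\psi_1(t)\|_2^2&\le Ce^{2\lambda t},\label{eq:second}\\
\big|e^{-\lambda t}s_N(t)-\kappa\big|&\le C\Big(e^{-ct}+\Big(\frac{e^{\lambda t}}N\Big)^c\Big).\label{eq:first}
\end{align}
\end{theorem}

For $\eta>0$, the scrambling time of a given realization of the couplings is $t_N(\eta):=\inf\{t\ge0:C_N(t)\ge\eta N\}$.

\begin{theorem}\label{thm:time}
There is $\eta_0>0$, depending only on $q$, such that for every $\eta\in(0,\eta_0]$,
\begin{equation*}
\lim_{N\to\infty}\mathbb P\Big(\Big|t_N(\eta)-\frac1\lambda\log\frac{\eta N}\kappa\Big|\le C\eta^c\Big)=1 .
\end{equation*}
\end{theorem}

\begin{remark}
In the units of \cite{MS}, our normalization corresponds to $\mathcal J=\sqrt{q/2}$. Theorem \ref{thm:mf} thus gives $\lambda=2\mathcal J(1+O(1/q))$, in agreement with \cite{RSS}. We do not prove that $C_N/N$ goes on to saturate at $1/2$, and we do not treat finite temperatures.
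\end{remark}

The rest of the paper has three sections. In Section \ref{sec:mf} we construct the limiting dynamics, prove Theorem \ref{thm:mf}, and show that the growth rate relaxes to $\lambda$ in operator norm. Section \ref{sec:count} contains the counting estimates for finite $N$. In Section \ref{sec:limit} we combine the two and prove Theorems \ref{thm:growth} and \ref{thm:time}. Two technical lemmas are proved in the appendices.

\section{Mean-field equation}\label{sec:mf}

We begin with the basic counting estimate, which will be used for both the limiting and the finite system.

\begin{lemma}\label{lem:gronwall}
Let $Q\ge1$ be self-adjoint with integer spectrum. Assume that $A$ maps $\{Q=n\}$ to $\{Q=n+1\}$ with norm at most $Cn$. Then $A+A^*$ is essentially self-adjoint on the vectors with bounded $Q$, and for $p\ge0$,
\begin{equation*}
\|Q^pe^{it(A+A^*)}\varphi\|\le e^{C_p|t|}\|Q^p\varphi\| .
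\end{equation*}
\end{lemma}

\begin{proof}
Vectors with bounded $Q$ are analytic for $A+A^*$, so Nelson's theorem \cite[Theorem X.39]{RS} applies. For $w=\min(Q,r)^p$, the commutator $[A+A^*,w]$ is bounded and satisfies $\|[A+A^*,w]\varphi\|\le C_p\|w\varphi\|$ uniformly in $r\geq1$. Apply Gronwall's lemma and let $r\to\infty$.
\end{proof}

All identities between unbounded operators below are understood on vectors in the domain of every power of the relevant counting operator. By the lemma, the evolutions preserve these vectors.

\subsection{A dynamics on trees}

A planar tree is either a single leaf $\Omega$, or a node carrying an ordered family of $q-1$ planar trees. A tree with $k$ nodes has $(q-2)k+1$ leaves. A node is \emph{terminal} if all its children are leaves. Let $\Tc$ be the Hilbert space with the finite planar trees as an orthonormal basis. Let $S$ count the leaves, and let $A$ replace a leaf by a terminal node, summed over all leaves.

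By the Schur test, Lemma \ref{lem:gronwall} applies with $Q=k+1$. We set
\begin{equation*}
L:=A+A^*,\qquad W_t:=e^{itL},\qquad u_t:=W_t\Omega,\qquad G(t):=(\Omega,u_t).
\end{equation*}
The function $G$ is positive definite, with $|G|\le1$ and $|G'|\le1$. It is real and even because $L$ anticommutes with $(-1)^k$.

Removing the root node gives $\Tc=\C\Omega\oplus\Tc^{\otimes(q-1)}$. We write $[a_1,\dots,a_{q-1}]$ for product vectors in the second summand, and put
\begin{equation*}
\Upsilon:=[\Omega,\dots,\Omega],\qquad Ja:=\sum_{r=1}^{q-1}[\Omega,\dots,a,\dots,\Omega],\qquad P:=|\Omega\rangle\langle\Omega| ,
\end{equation*}
with $a$ in position $r$. For an operator $X$ on $\Tc$, let $X^+$ vanish on $\Omega$ and act on $\Tc^{\otimes(q-1)}$ as the sum of $X$ over the $q-1$ factors. Put $\partial X:=X-X^+$. Then
\begin{equation*}
\partial S=P,\qquad\partial L=|\Omega\rangle\langle\Upsilon|+|\Upsilon\rangle\langle\Omega| .
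\end{equation*}
Since $\partial[L,X]=[L,\partial X]+[\partial L,X^+]$ and $X^+\Upsilon=J(\partial X)\Omega$, we have
\begin{equation}\label{eq:M}
\partial[L,X]=\Mc(\partial X),\qquad \Mc B:=[L,B]+|\Omega\rangle\langle JB^*\Omega|-|JB\Omega\rangle\langle\Omega| .
\end{equation}

Duhamel's formula for $L=L^++\partial L$ gives
\begin{equation}\label{eq:root}
u_t=G(t)\Omega+i\int_0^tG(t-s)[u_s,\dots,u_s]\,ds .
\end{equation}
As $G'(t)=i(\Upsilon,u_t)$, it follows that $G$ solves \eqref{eq:SD}.

Let $F(t,t'):=(u_t,Su_{t'})$. In $[A^*,A]$, the terms that create and remove nodes at different positions cancel. Thus $[A^*,A]$ is the number of leaves minus the number of terminal nodes, and lies between $\frac{q-2}{q-1}S$ and $S$. Moreover $-[L,[L,S]]=2(q-2)[A^*,A]$. Hence $y(t)=F(t,t)$ satisfies $\lambda_-^2y\le y''\le\lambda_+^2y$, with $y(0)=1$ and $y'(0)=0$, so that
\begin{equation}\label{eq:virial}
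\cosh(\lambda_-t)\le F(t,t)\le\cosh(\lambda_+t).
\end{equation}

\subsection{The ladder equation and proof of Theorem \ref{thm:mf}}

For a function $Y$ on $[0,\infty)^2$, define
\begin{equation*}
\Kc Y(t,t'):=(q-1)\int_0^t\!\!\int_0^{t'}G(t-s)G(t'-s')G(s-s')^{q-2}\,Y(s,s')\,ds'\,ds .
\end{equation*}
By \eqref{eq:root}, the function $F_X(t,t'):=(u_t,Xu_{t'})$ satisfies
\begin{equation}\label{eq:ladder}
F_X(t,t')=(u_t,(\partial X)u_{t'})+\Kc F_X(t,t').
\end{equation}
In particular $F=G\otimes G+\Kc F$. We write $T=(t+t')/2$ and $\tau=t-t'$. The next lemma is proved in Appendix \ref{app:ladder}.

\begin{lemma}\label{lem:ladder}
The function $G$ tends to $0$, and there is a unique $\lambda>0$ with $\|K_\lambda\|=1$. There is also $\gamma\in(0,\lambda/4)$ with the following properties. Let $Y,Y_0$ be continuous and exponentially bounded, with $Y=Y_0+\Kc Y$.
\begin{enumerate}
\item If $Y_0$ is bounded, then $Y=e^{\lambda T}Y_\infty(\tau)+O(e^{(\lambda-2\gamma)T})$ uniformly on $[0,\infty)^2$, for a bounded function $Y_\infty$. For $Y=F$ we have $\kappa:=Y_\infty(0)>0$.
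\item If $Y_0=O(e^{2(\lambda-2\gamma)T})$, then $Y=O(e^{2(\lambda-\gamma)T})$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
We have constructed a solution of \eqref{eq:SD}, and uniqueness follows from Gronwall's lemma. Lemma \ref{lem:ladder} gives the decay of $G$, the exponent $\lambda$, and
\begin{equation}\label{eq:Fasym}
F(t,t)=\kappa e^{\lambda t}+O(e^{(\lambda-2\gamma)t}).
\end{equation}
Comparing with \eqref{eq:virial}, we find $\lambda_-\le\lambda\le\lambda_+$.
\end{proof}

\subsection{Relaxation of the growth rate}

The deviation from growth at rate $\lambda$ is measured by the operators
\begin{equation*}
E:=-i[L,S]-\lambda S,\qquad B_t:=\partial(W_t^*EW_t).
\end{equation*}
By \eqref{eq:M},
\begin{equation}\label{eq:Bflow}
B_t'=-i\Mc B_t,\qquad B_0=-i\Mc P-\lambda P .
\end{equation}
The operator $B_0$ is self-adjoint, with range in the span of $\Omega$ and $\Upsilon$.

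\begin{proposition}\label{prop:B}
For $t,p\ge0$, we have $\|B_t\|\le Ce^{(\lambda-\gamma)t}$ and $\|S^pB_tS^p\|\le C_pe^{C_pt}$.
\end{proposition}

\begin{proof}
We first bound $y_t:=Eu_t$. By \eqref{eq:ladder}, part 1 of Lemma \ref{lem:ladder} applies to both $F$ and $F_E$. Since $\partial_T(e^{-\lambda T}F)=e^{-\lambda T}F_E$ and $e^{-\lambda T}F$ is bounded, the leading term of $F_E$ vanishes. Thus $F_E=O(e^{(\lambda-2\gamma)T})$.

Applying $E=B_0+E^+$ to \eqref{eq:root} gives
\begin{equation*}
y_t-B_0u_t=i\int_0^tG(t-s)z_s\,ds,\qquad z_s:=\sum_{r=1}^{q-1}[u_s,\dots,y_s,\dots,u_s].
\end{equation*}
With $Y(t,t'):=(y_t,y_{t'})$, we have
\begin{equation*}
(z_s,z_{s'})=(q-1)G(s-s')^{q-2}Y(s,s')+(q-1)(q-2)G(s-s')^{q-3}F_E(s,s')^2 .
\end{equation*}
The cross terms $(B_0u_t,y_{t'})=(EB_0u_t,u_{t'})$ are bounded. Therefore $Y-\Kc Y=O(e^{2(\lambda-2\gamma)T})$, and part 2 of Lemma \ref{lem:ladder} yields
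\begin{equation}\label{eq:Eu}
\|Eu_t\|\le Ce^{(\lambda-\gamma)t}.
\end{equation}

Now let $W^0_t:=e^{itL^+}$ and $\Delta_t:=W_t-W^0_t=i\int_0^tW^0_s(\partial L)W_{t-s}\,ds$. Since $(W_t^*EW_t)^+=W_t^{0*}E^+W^0_t$,
\begin{equation}\label{eq:Bformula}
B_t=W_t^{0*}B_0W_t^0+W_t^*E\Delta_t+\Delta_t^*EW_t^0 .
\end{equation}
We have $W^0_s\Omega=\Omega$ and $W^0_s\Upsilon=[u_s,\dots,u_s]$. Hence
\begin{equation*}
\|E\Delta_t\|\le C\int_0^t(1+\|Eu_s\|)\,ds,
\end{equation*}
and the first bound follows from \eqref{eq:Eu}. The second follows from \eqref{eq:Bformula} and Lemma \ref{lem:gronwall}, because each term contains a factor $B_0$ or $\partial L$, supported on the span of $\Omega$ and $\Upsilon$.
\end{proof}

Let $\Tc_s\subset\Tc$ consist of the vectors whose coefficients do not depend on the order of the children at any node. Equivalently, $\Tc_s=\C\Omega\oplus\operatorname{Sym}^{q-1}\Tc_s$. This space is invariant under $A,A^*,S,J$ and $B_t$. From now on we restrict these operators to $\Tc_s$.

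\section{Propagation of the counting operators}\label{sec:count}

\subsection{Expansion over hypergraphs}

We regard $O_t:=\psi_1(t)$ as a vector in the space of random elements of the Clifford algebra, with norm $\|X\|^2=\E\tr X^*X$. Write $g_I=a_I+a_I^*$, where $a_I=\partial/\partial g_I$.

A \emph{configuration} is a family $m=(m_I)$ of nonnegative integers. We view it as a hypergraph with $m_I$ copies of the edge $I$. The degree of a vertex $j$ is $\sum_{I\ni j}m_I+\mathbf 1_{j=1}$. Let $V(m)$ be the set of vertices of positive degree and $\Odd(m)$ the set of those of odd degree. A \emph{leaf} is a vertex of degree one. With $\mathrm h_k$ the normalized Hermite polynomials, the vectors
\begin{equation*}
e_m:=\prod_I\mathrm h_{m_I}(g_I)\ \psi_{\Odd(m)}
\end{equation*}
are orthonormal, and $e_0=\psi_1$. Let $\Hc$ be their closed span.

Put $c_I:=a_I\Psi_I$, where $\Psi_I$ acts by left multiplication. Then $c_I^*e_m$ equals $\sqrt{m_I+1}\,e_{m+I}$ up to a phase. If $I$ and $I'$ are disjoint, then $c_I$ and $c_I^*$ commute with $c_{I'}$ and $c_{I'}^*$. The commutator $[\Psi_I,\psi_\Lambda]$ equals $2\Psi_I\psi_\Lambda$ if $|I\cap\Lambda|$ is odd, and vanishes otherwise. Hence, on $\Hc$,
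\begin{equation*}
\Lc:=[H_N,\cdot\,]=\Ac+\Ac^*,\qquad\Ac:=d^{-1/2}\sum_Ic_I^*\,\mathbf 1\{|I\cap\Odd(m)|\text{ is odd}\}.
\end{equation*}
The indicator commutes with $c_I$, since $q$ is even. We write $U_t:=e^{it\Lc}$, so that $O_t=U_te_0$.

A \emph{move} is a transition $m\to m+I$ that occurs in $\Ac$. In a move, $I$ always meets $V(m)$. The move is a \emph{collision} if $|I\cap V(m)|\ge2$. It is \emph{regular} if $I\cap V(m)$ is a single leaf. In the remaining moves, $I\cap V(m)$ is a single vertex of degree at least three.

Besides $\Sc=|\Odd(m)|$, we use two counting operators that are diagonal in the basis $(e_m)$. With $|m|=\sum_Im_I$, they are $\Qc:=|m|+1$ and the \emph{defect}
\begin{align*}
\Dc:={}&\big|\Sc-(q-2)|m|-1\big|+\#\{\text{vertices of degree at least }3\}\\
&+\#\{\text{connected components of $V(m)$ not containing }1\}.
\end{align*}
We have $\Sc\le|V(m)|\le q\Qc$, $\Dc\le C\Qc$ and $\Dc e_0=0$. The key property is that \emph{only collisions change $\Dc$}, and they change it by at most $C$.

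\subsection{Moment estimates}

By the Cauchy--Schwarz inequality in the basis $(e_m)$,
\begin{equation}\label{eq:creation}
\Big\|\sum_Ic_I^*\varphi_I\Big\|^2\le\sum_I\|\Qc^{1/2}\varphi_I\|^2 .
\end{equation}
From a given configuration there are at most $Cd\Qc$ moves. At most $Cd\Qc^2/N$ of them are collisions, and at most $d\Dc$ are neither regular nor collisions. By \eqref{eq:creation}, the parts of $\Lc$ made of these three classes of moves and their reverses map $\varphi$ to vectors of norm at most
\begin{equation}\label{eq:moves}
C\|\Qc\varphi\|,\qquad CN^{-1/2}\|\Qc^{3/2}\varphi\|,\qquad C\|(\Dc+1)^{1/2}\Qc^{1/2}\varphi\|,
\end{equation}
respectively. For the reverse moves we took adjoints, and used that a move changes $\Qc$ and $\Dc$ by bounded amounts. These bounds remain true if the matrix elements are multiplied by arbitrary numbers of modulus at most one.

To avoid higher moments, we truncate the counts. For $1\le n\le N$, set
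\begin{equation*}
f(x):=1-e^{-x},\qquad\delta_n:=\sqrt{n/N},\qquad h_n:=\min\Big(1,\frac\Qc n+\frac\Dc{n\delta_n}\Big).
\end{equation*}
Note that $\frac12\min(x,1)\le f(x)\le\min(x,1)$.

\begin{proposition}\label{prop:count}
For $t,p\ge0$ and $1\le n\le N$,
\begin{align}
\|\Qc^pU_t\varphi\|&\le e^{C_pt}\|\Qc^p\varphi\|,\label{eq:Q}\\
\|\Dc U_t\varphi\|&\le\|\Dc\varphi\|+Ce^{Ct}N^{-1/2}\|\Qc^{3/2}\varphi\|,\label{eq:D}\\
\|h_nO_t\|&\le\frac1n+C\int_0^t\|f(\Qc/n)O_s\|\,ds.\label{eq:h}
\end{align}
\end{proposition}

\begin{proof}
The first bound is Lemma \ref{lem:gronwall}. Only collisions contribute to $[\Lc,\Dc]$, so \eqref{eq:D} follows from \eqref{eq:moves}, \eqref{eq:Q} and Duhamel's formula.

A move changes $h_n$ only if $\Qc\le n+1$ at both of its ends. The change is at most $C/(n\delta_n)$ for a collision, and at most $1/n$ otherwise. On $\{\Qc\le n+1\}$ we have $N^{-1/2}\Qc^{3/2}\le C\delta_n\Qc$. Thus \eqref{eq:moves} gives
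\begin{equation*}
\|[\Lc,h_n]\varphi\|\le\frac Cn\|\Qc\mathbf 1_{\Qc\le n+1}\varphi\|\le C\|f(\Qc/n)\varphi\| ,
\end{equation*}
and \eqref{eq:h} follows by integration.
\end{proof}

\section{Mean-field limit up to the scrambling time}\label{sec:limit}

We first lift the operators of Section \ref{sec:mf} to $\Hc$, and then prove Theorems \ref{thm:growth} and \ref{thm:time}.

\subsection{Definitions and notations}

A \emph{labelled tree} $\sigma$ rooted at $j$ is built from the single leaf $j$ by repeatedly attaching, at a leaf, an edge whose other $q-1$ vertices are new. We denote by $|\sigma|$ its number of edges and by $V(\sigma)\ni j$ its vertex set. Its edges play the role of the nodes of Section \ref{sec:mf}, so a vector $a\in\Tc_s$ has a well-defined coefficient $a(\sigma)$.

Let $c_\sigma^*$ be the product of the $c_I^*$, $I\in\sigma$, with parents acting before their children. Two edges of $\sigma$ are disjoint unless one is the parent of the other, so all such orders give the same product.

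Let $\Hc'\subset\Hc\otimes\C^N$ be spanned by the vectors $(e_m,j)$ such that $j$ is a leaf of $m$. We call $(m,j,\sigma)$ \emph{compatible} if $\sigma$ is rooted at $j$ and $V(\sigma)\cap V(m)=\{j\}$. The grafting map from $\Hc'\otimes\Tc_s$ to $\Hc$, and the lift of an operator $B$ on $\Tc_s$, are
\begin{equation*}
\bT\big((e_m,j)\otimes a\big):=\sum_{\sigma:\ (m,j,\sigma)\text{ compatible}}d^{-|\sigma|/2}a(\sigma)\,c_\sigma^*e_m,\qquad\Gamma(B):=\bT(1\otimes B)\bT^* .
\end{equation*}
Thus $\Gamma(B)$ lets $B$ act on each pendant tree. In particular, $\Gamma(P)$ is the number of leaves. Errors will be measured by the weight
\begin{equation*}
\varpi:=N^{-1/2}\Qc^{3/2}+(\Dc+1)^{1/2}\Qc^{1/2},
\end{equation*}
which is much smaller than $\Qc$ when $\Dc+1\ll\Qc\ll N$. The following lemma is proved in Appendix \ref{app:graft}.

\begin{lemma}\label{lem:graft}
There is a constant $p$ such that, with $|B|_p:=\|S^pBS^p\|$,
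\begin{align}
\|\Gamma(B)\varphi\|&\le C\|B\|\,\|\Qc\varphi\|+C|B|_p\|\Qc^{1/2}\varphi\|,\label{eq:lift}\\
\big\|\big([\Lc,\Gamma(B)]-\Gamma(\Mc B)\big)\varphi\big\|&\le C|B|_p\|\varpi\varphi\|.\label{eq:transfer}
\end{align}
Moreover, for $t\ge0$,
\begin{equation}\label{eq:short}
|s_N(t)-F(t,t)|\le Ce^{Ct}N^{-1/2}.
\end{equation}
\end{lemma}

We deduce a bound on the operator $\Ec:=-i[\Lc,\Qc]-\lambda\Qc$.

\begin{proposition}\label{prop:window}
For $\ell\ge0$ and $\varphi\in\Hc$ with bounded $\Qc$,
\begin{equation*}
\|\Ec U_\ell\varphi\|\le Ce^{(\lambda-\gamma)\ell}\|\Qc\varphi\|+Ce^{C\ell}\sup_{0\le s\le\ell}\|\varpi U_s\varphi\| .
\end{equation*}
\end{proposition}

\begin{proof}
The diagonal operator $\Theta:=\Gamma(P)-(q-2)\Qc$ satisfies $|\Theta|\le\Dc+q\le C\varpi$. Regular moves leave it unchanged, and the other moves change it by at most $C$. Hence $\|[\Lc,\Theta]\chi\|\le C\|\varpi\chi\|$ by \eqref{eq:moves}. Together with \eqref{eq:Bflow} and \eqref{eq:transfer} for $B=P$, this gives
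\begin{equation*}
\big\|\big((q-2)\Ec-\Gamma(B_0)\big)\chi\big\|\le C\|\varpi\chi\| .
\end{equation*}
Next, differentiating $U_{\ell-s}\Gamma(B_{\ell-s})U_s\varphi$ and using \eqref{eq:Bflow}, we get
\begin{equation*}
\Gamma(B_0)U_\ell\varphi=U_\ell\Gamma(B_\ell)\varphi-i\int_0^\ell U_{\ell-s}\big([\Lc,\Gamma(B_{\ell-s})]-\Gamma(\Mc B_{\ell-s})\big)U_s\varphi\,ds .
\end{equation*}
We conclude by Lemma \ref{lem:graft}, Proposition \ref{prop:B} and $\Qc^{1/2}\le\varpi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth}}

Let $\varepsilon\in(0,1)$ be a constant, to be chosen below. We may assume $\varepsilon N\ge1$, since the theorem is trivial for bounded $N$. Define
\begin{equation*}
M:=\sup\big\{ne^{-\lambda t}\|f(\Qc/n)O_t\|:\ t\ge0,\ 1\le n\le\varepsilon N\big\}.
\end{equation*}
Then $1/2\le M\le N$, and \eqref{eq:h} gives
\begin{equation}\label{eq:hM}
\|h_nO_t\|\le CMe^{\lambda t}/n,\qquad1\le n\le\varepsilon N .
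\end{equation}
Until $\varepsilon$ is fixed, the constants do not depend on it.

\medskip\noindent\emph{Step 1: an almost conserved vector.}
For $x\in(0,1]$, put
\begin{equation*}
n_t:=e^{\lambda t}/x,\qquad\Phi_t:=x^{-1}U_{-t}f(\Qc/n_t)O_t .
\end{equation*}
We claim that, whenever $t_0\le t$ and $n_t\le\varepsilon N$,
\begin{equation}\label{eq:increment}
\|\Phi_t-\Phi_{t_0}\|\le CM\big(e^{-ct_0}+(n_t/N)^c\big).
\end{equation}
Write $n=n_t$. A move changes $\Qc$ by one, so Taylor's formula and \eqref{eq:moves} give
\begin{equation*}
\big\|\big([\Lc,f(\Qc/n)]-n^{-1}e^{-\Qc/n}[\Lc,\Qc]\big)\chi\big\|\le Cn^{-1}\|f(\Qc/n)\chi\| .
\end{equation*}
Since $n_t'=\lambda n_t$, it follows that
\begin{equation}\label{eq:Phiprime}
\|\Phi_t'\|\le e^{-\lambda t}\|e^{-\Qc/n}\Ec O_t\|+CMe^{-\lambda t}.
\end{equation}

For $0\le\ell\le t$, we cut the state at the beginning of the window $[t-\ell,t]$. Set $\varphi:=\mathbf 1_{h_n<1}O_{t-\ell}$ and $w:=Me^{\lambda(t-\ell)}$. By \eqref{eq:hM},
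\begin{equation*}
\|O_{t-\ell}-\varphi\|\le Cw/n,\qquad\|\Qc\varphi\|\le Cw,\qquad\|\Dc\varphi\|+N^{-1/2}\|\Qc^{3/2}\varphi\|\le C\delta_nw .
\end{equation*}
We decompose
\begin{equation*}
\|e^{-\Qc/n}\Ec O_t\|\le\|e^{-\Qc/n}\Ec U_\ell(O_{t-\ell}-\varphi)\|+\|\Ec U_\ell\varphi\|=:I+II .
\end{equation*}
For $I$, the operator $e^{-\Qc/n}\Ec$ has norm at most $Cn$, so $I\le Cw$.

For $II$, we use \eqref{eq:Q}, \eqref{eq:D} and $\|(\Dc+1)^{1/2}\Qc^{1/2}\chi\|^2\le\|(\Dc+1)\chi\|\,\|\Qc\chi\|$ to obtain
\begin{equation*}
\sup_{0\le s\le\ell}\|\varpi U_s\varphi\|\le Ce^{C\ell}\big(\delta_n^{1/2}w+w^{1/2}\big).
\end{equation*}
Proposition \ref{prop:window} and $M\ge1/2$ now give
\begin{equation*}
e^{-\lambda t}(I+II)\le CM\big(e^{-\gamma\ell}+e^{C\ell}\theta_t\big),\qquad\theta_t:=\max\big((n_t/N)^{1/4},e^{-\lambda t/2}\big)\le1 .
\end{equation*}
Choose $\ell=c_0\log(1/\theta_t)$, with $c_0$ so small that $\ell\le t$ and $e^{C\ell}\le\theta_t^{-1/2}$. Then \eqref{eq:Phiprime} becomes $\|\Phi_t'\|\le CM\theta_t^c$. Both entries in the definition of $\theta_t$ are exponential in $t$, and integration proves \eqref{eq:increment}.

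\medskip\noindent\emph{Step 2: the second moment.}
Fix $t_0$ large and $\varepsilon$ small, so that the right-hand side of \eqref{eq:increment} is at most $M/2$. Consider a pair $(n,t)$ in the definition of $M$. If $n<e^{\lambda t}$, it contributes at most $1$. If $t\le t_0$, it contributes at most $\|\Qc O_t\|\le e^{Ct_0}$. Otherwise, with $x=e^{\lambda t}/n$, it contributes
\begin{equation*}
\|\Phi_t\|\le\|\Phi_{t_0}\|+M/2\le e^{Ct_0}+M/2 .
\end{equation*}
Hence $M\le C$. As $\Sc\le\min(q\Qc,N)\le CNf(\Qc/\varepsilon N)$, we obtain $\|\Sc O_t\|\le Ce^{\lambda t}$, which is \eqref{eq:second}.

\medskip\noindent\emph{Step 3: the first moment.}
Let $y:=e^{\lambda t}/N$. If $y>\varepsilon^2$, then \eqref{eq:first} follows from \eqref{eq:second}. Otherwise take $x=\sqrt y$, so that $n_t=N\sqrt y\le\varepsilon N$. For $s\le t$ and $n=n_s$, we have the pointwise bound
\begin{equation*}
|\Sc-(q-2)nf(\Qc/n)|\le(\Dc+q+q\Qc^2/n)\mathbf 1_{h_n<1}+(\Sc+qn)\mathbf 1_{h_n=1}.
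\end{equation*}
By \eqref{eq:hM}, \eqref{eq:second} and the Cauchy--Schwarz inequality, the mean of the right-hand side in the state $O_s$ is at most $C(\delta_ne^{\lambda s}+1+e^{2\lambda s}/n)$. Therefore
\begin{equation*}
\big|e^{-\lambda s}s_N(s)-(q-2)(e_0,\Phi_s)\big|\le C\big(y^{1/4}+e^{-\lambda s}\big).
\end{equation*}
We use this at $s=t$ and at some $s=t_1\le t$. Combining with \eqref{eq:increment}, \eqref{eq:short} and \eqref{eq:Fasym}, we find
\begin{equation*}
|e^{-\lambda t}s_N(t)-\kappa|\le C\big(e^{-ct_1}+y^c+e^{Ct_1}N^{-1/2}\big).
\end{equation*}
Take $t_1=\min(t,c_1\log N)$ with $c_1$ small. Since $N^{-1}\le y$, this proves \eqref{eq:first}.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:time}}

Changing the couplings from $g$ to $g'$ changes $H_N$ by $|g-g'|/(2\sqrt d)$ in the norm $\|\cdot\|_2$. By Duhamel's formula, $\sqrt{C_N(t)}=\|\Sc^{1/2}\psi_1(t)\|_2$ is then Lipschitz in $g$, with constant $t\sqrt{N/d}\le Ct/N$. The Gaussian Poincar\'e inequality gives
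\begin{equation*}
\E\big(\sqrt{C_N(t)}-\sqrt{s_N(t)}\big)^2\le2\operatorname{Var}\sqrt{C_N(t)}\le Ct^2/N^2 .
\end{equation*}
Moreover, $\|[H_N,\psi_1]\|_2^2=d^{-1}\sum_{I\ni1}g_I^2$ has mean one and tends to one in probability. Thus $\sqrt{C_N}$ and $\sqrt{s_N}$ are $2\sqrt N$-Lipschitz in time, with probability tending to one. By Chebyshev's inequality on a grid of mesh $1/N$,
\begin{equation}\label{eq:quenched}
\sup_{t\le\lambda^{-1}\log N}\big|\sqrt{C_N(t)}-\sqrt{s_N(t)}\big|\longrightarrow0\quad\text{in probability.}
\end{equation}
Put $t_\pm:=\lambda^{-1}\log(\eta N/\kappa)\pm C_1\eta^c$. If $C_1$ is large and $\eta_0$ is then chosen small, we have $t_+\le\lambda^{-1}\log N$, and \eqref{eq:first} gives
\begin{equation*}
\limsup_{N\to\infty}\ \sup_{t\le t_-}\frac{s_N(t)}N<\eta<\liminf_{N\to\infty}\frac{s_N(t_+)}N .
\end{equation*}
By \eqref{eq:quenched}, $t_-\le t_N(\eta)\le t_+$ with probability tending to one.\hfill$\square$

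\appendix

\section{Spectral analysis of the ladder equation}\label{app:ladder}

In this appendix we prove Lemma \ref{lem:ladder}.

\medskip\noindent\emph{Decay of $G$.}
Put $\Sigma:=G^{q-1}$. By \eqref{eq:SD}, $\hat G(z)=(z+\hat\Sigma(z))^{-1}$ for $\Re z>0$. Both $G$ and $\Sigma$ are even and positive definite, with value $1$ at $0$. On a line $z=r+i\omega$, $r>0$, the functions $\Re\hat G$ and $\Re\hat\Sigma$ are therefore nonnegative, and each has integral $\pi$. Their product is at most $|\hat G|\Re(z+\hat\Sigma)\le1$. It is thus bounded by its square root, hence by $\frac12(\Re\hat G+\Re\hat\Sigma)$. By Parseval's identity,
\begin{equation*}
\int_\R G(t)^qe^{-2r|t|}\,dt=\frac2\pi\int_\R\Re\hat G\,\Re\hat\Sigma\,d\omega\le2 .
\end{equation*}
Since $q$ is even, $G\in L^q(\R)$. As $G$ is Lipschitz, it tends to $0$.

\medskip\noindent\emph{The operators $K_z$.}
Write $z=x+iy$. From $|G'|\le1$ we get $|\hat G(z)|\le(1+1/x)/|z|$. Hence, for $x\ge x_0>0$,
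\begin{equation}\label{eq:mu}
\|\mu_z\|_{L^\infty}+\|\mu_z\|_{L^2}\le\frac{C(x_0)}{1+|y|}.
\end{equation}
Both $v$ and $\mu_z$ vanish at infinity, so $K_z$ is an analytic family of compact operators.

Let $\Fc$ be the unitary Fourier transform. For real $x>0$ we have $\mu_x=b^2$, where $b(\omega):=|\hat G(x/2+i\omega)|$ is even and strictly positive. Thus $K_x=(b\Fc v)^*(b\Fc v)$ has the same nonzero eigenvalues as $b\,\Fc v^2\Fc^*\,b$. The function $v^2$ is even and positive definite, and lies in $L^2$ because $2(q-2)\ge q$. So $\Fc v^2\Fc^*$ is the convolution with an even nonnegative function $\rho\in L^1\cap L^2$, and $\rho*\rho>0$ near the origin. Consequently, the kernels of the even powers of $b\,\Fc v^2\Fc^*\,b$ are positive on neighbourhoods of the diagonal that exhaust $\R^2$.

We use the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}: a compact, nonnegative, positivity preserving and ergodic operator on an $L^2$ space has a simple top eigenvalue, with a strictly positive eigenfunction. It follows that $k(x):=\|K_x\|$ is a simple eigenvalue of $K_x$, with an eigenvector $\phi_x$ such that $\Fc(v\phi_x)>0$.

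For complex $z$ we have $|\mu_z(\omega)|=b(\omega+y/2)\,b(\omega-y/2)$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|(\phi,K_z\phi')|^2\le\big(e^{iy\tau/2}\phi,K_xe^{iy\tau/2}\phi\big)\big(e^{-iy\tau/2}\phi',K_xe^{-iy\tau/2}\phi'\big).
\end{equation}
In particular $\|K_z\|\le k(x)$, and $\log k$ is convex by the three lines theorem. Since $k(x)\le4(q-1)/x^2$, the function $k$ is strictly decreasing, with negative one-sided derivatives.

\medskip\noindent\emph{Laplace inversion.}
Let $Y=Y_0+\Kc Y$ with $Y_0=O(e^{aT})$, $a\ge0$. Extend both functions by zero outside $[0,\infty)^2$, and denote by a tilde the Laplace transform in $T$ at fixed $\tau$. For $x>a$, the map $z\mapsto\tilde Y_0(z)\in L^2(d\tau)$ is analytic. It is bounded for $x\ge a'>a$, and square integrable on vertical lines by Plancherel's theorem. For large $x$, the equation reads $\tilde Y=\tilde Y_0+\mu_z(-i\partial)v^2\tilde Y$, that is,
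\begin{equation}\label{eq:resolvent}
\tilde Y(z)-\tilde Y_0(z)=\mu_z(-i\partial)\,v\,(1-K_z)^{-1}v\,\tilde Y_0(z).
\end{equation}
By \eqref{eq:mu}, for large $|y|$ the right-hand side is bounded in $L^\infty(d\tau)$ by a constant times $\|\tilde Y_0(z)\|_{L^2}/(1+|y|)$. We may therefore invert the transform, and move the contour to any line $x=a'>a$ on which $1-K_z$ is invertible. This gives $Y=O(e^{a'T})$, up to the residues at the poles that were crossed.

If $k<1$ on $(0,\infty)$, there would be no pole, and $F=O(e^{a'T})$ for every $a'>0$. This contradicts \eqref{eq:virial}. Hence there is a unique $\lambda>0$ with $k(\lambda)=1$, and there is no pole with $x>\lambda$.

Suppose that $K_{\lambda+iy}\phi=\phi\ne0$. By \eqref{eq:CS}, both $e^{iy\tau/2}\phi$ and $e^{-iy\tau/2}\phi$ are multiples of $\phi_\lambda$. Then $e^{iy\tau}$ is constant on a set of positive measure, so $y=0$. By \eqref{eq:mu} and the analytic Fredholm theorem \cite[Theorem VI.14]{RS}, there are only finitely many poles with $x\ge\lambda/2$. We can thus choose $\gamma\in(0,\lambda/4)$ so that $\lambda$ is the only pole with $x\ge\lambda-2\gamma$. This pole is simple, because the simple eigenvalue $k$ extends analytically near $\lambda$ and $k'(\lambda)<0$.

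The expansion in part 1 follows with $a'=\lambda-2\gamma$, and part 2 follows with $a'=2(\lambda-\gamma)>\lambda$. Finally, for $Y_0=G\otimes G$, the function $\tilde Y_0(x)$ is the convolution kernel $\check\mu_x$ of $\mu_x(-i\partial)$. The value of \eqref{eq:resolvent} at $\tau=0$ is then $(v\check\mu_x,(1-K_x)^{-1}v\check\mu_x)$. With $\|\phi_\lambda\|=1$, its residue is
\begin{equation*}
\kappa=\frac{|(v\phi_\lambda,\check\mu_\lambda)|^2}{|k'(\lambda)|}.
\end{equation*}
This is positive, since $\Fc(v\phi_\lambda)>0$ and $\mu_\lambda>0$.\hfill$\square$

\section{Technical bounds for the grafting map}\label{app:graft}

In this appendix we prove Lemma \ref{lem:graft}. We repeatedly use the Schur test in the following form: a matrix with entries of modulus at most one, and with at most $\alpha$ nonzero entries in each row and $\beta$ in each column, has norm at most $\sqrt{\alpha\beta}$.

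\subsection{Factorization and proof of \eqref{eq:lift}}

Consider the Hilbert space with orthonormal basis $(m,j,\sigma)$, where $j$ is a leaf of $m$ and $\sigma$ is any labelled tree rooted at $j$. Let $\Pi$ be the projector on compatible triples. Then $\bT=\bG\iota$, where
\begin{equation*}
\iota\big((e_m,j)\otimes a\big):=\sum_\sigma d^{-|\sigma|/2}a(\sigma)\,(m,j,\sigma),\qquad\bG(m,j,\sigma):=\mathbf 1_{\text{compatible}}\ c_\sigma^*e_m .
\end{equation*}
For a compatible triple, $c^*_\sigma e_m$ is a phase times $e_{m+\sigma}$. We write $n=|m|+1$ and $k=|\sigma|$, and record three facts.

\begin{itemize}
\item[(F1)] On trees with $k$ edges, $\iota^*\iota=\prod_{i<k}r_i$, where $r_i:=d^{-1}\binom{N-1-(q-1)i}{q-1}$, and $r_i:=0$ if there are not enough labels. Indeed, each labelled tree comes from $(q-1)!^k$ labelled planar trees. Since $1-Ci/N\le r_i\le1$, the map $\iota$ is a contraction.

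\item[(F2)] For fixed $n$ and $k$, $\|(1-\Pi)\iota\|^2\le Ckn/N$. Indeed, the coefficients of a vector in the range of $\iota$ do not depend on the labels of $\sigma$. Under a uniform labelling, each of the $(q-1)k$ vertices other than $j$ lies in $V(m)$ with probability at most $qn/(N-1)$.

\item[(F3)] A configuration $m'$ has at most $2|V(m')|$ representations $m'=m+\sigma$ by compatible triples. For fixed $k$, at most $C(k+1)$ of them have a given vertex in $V(\sigma)$.
\end{itemize}

To see (F3), note that $\sigma$ is empty if $j$ has degree one in $m'$. Otherwise $j$ has degree two, and $\sigma$ is the whole branch of $m'$ behind one of the edges at $j$. Now let two such branches $\sigma,\sigma'$ with $k\ge1$ edges share a vertex. If the root of $\sigma'$ were not in $V(\sigma)$, the connected tree $\sigma$ would be strictly contained in $\sigma'$, which is impossible. This leaves at most $2|V(\sigma)|$ choices for $\sigma'$.

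By (F3), $\|\bG\chi\|\le C\|(n+k)^{1/2}\chi\|$. The map $\bT$ intertwines $n+k$ with $\Qc$, and $n$ commutes with $1\otimes B$. Hence
\begin{equation*}
\|\Gamma(B)\varphi\|\le C\|B\|\,\|n^{1/2}\bT^*\varphi\|+C\|S^{1/2}B\|\,\|\bT^*\varphi\| ,
\end{equation*}
which gives \eqref{eq:lift}.

\subsection{The intertwining relation}

Let $\Ac'$ act on $(e_m,j)$ as $\Ac$ acts on $e_m$, keeping only the edges $I\not\ni j$. Put $\Lc':=\Ac'+\Ac'^*$. Define $R:\Hc'\otimes\Tc_s\to\Hc$ through its adjoint,
\begin{equation*}
R^*e_m:=d^{-1/2}\sum_{I:\ m\to m+I\text{ regular}}\ \ \sum_{j\in I\setminus V(m)}(c_I^*e_m,j)\otimes\Omega .
\end{equation*}
We claim that
\begin{equation}\label{eq:intertwine}
\Lc\bT=\bT(\Lc'+L)+R+Z,
\end{equation}
where the restriction $Z_k$ of $Z$ to trees with $k$ nodes satisfies
\begin{equation}\label{eq:Z}
\|Z_k\chi\|\le C(k+1)^3\big\|\big(N^{-1/2}n+(\Dc(m)+1)^{1/2}\big)\chi\big\| .
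\end{equation}

Let $A^{\rm lab}$ attach an edge with $q-1$ vertices outside $V(\sigma)$ at a leaf of $\sigma$, with amplitude $d^{-1/2}$. On trees with $k$ edges, it and its adjoint have norm at most $C(k+1)$. Directly from the definitions,
\begin{equation}\label{eq:lab}
A^{\rm lab}\iota=\iota A,\qquad (A^{\rm lab})^*\iota=r_{k-1}\,\iota A^*\quad\text{on trees with $k\ge1$ nodes.}
\end{equation}
We now fix $n$ and $k$, and sort the terms of $\Lc\bG(m,j,\sigma)$ for a compatible triple.

\medskip\noindent\emph{Adding an edge $I$.} There are three cases.

\smallskip
(a) The edge $I$ is disjoint from $V(\sigma)$. Then $c_I^*$ commutes with $c_\sigma^*$, and the parity condition is the same for $m$ and $m+\sigma$. These terms give exactly $\bG\Ac'$.

\smallskip
(b) The set $I\cap V(m+\sigma)$ is a single vertex, which lies in $V(\sigma)$. This vertex has odd degree, so it is a leaf of $\sigma$. Since $c_I^*c_\sigma^*=c^*_{\sigma+I}$, these terms give exactly $\bG A^{\rm lab}$.

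\smallskip
(c) The edge $I$ meets $V(\sigma)$ and $|I\cap V(m+\sigma)|\ge2$. For each triple there are at most $Cd(k+1)(n+k)/N$ such edges. For fixed $I$, the restriction of $\bG$ to the triples with $V(\sigma)\cap I\neq\emptyset$ has squared norm at most $C(k+1)$, by (F3). By \eqref{eq:creation}, these terms have norm at most $C(k+1)(n+k)N^{-1/2}$.

\medskip\noindent\emph{Removing an edge $I$.} Put $m':=m+\sigma-I$. There are four cases.

\smallskip
(d) The edge $I$ belongs to $m$ and $j\notin I$. Then $I$ is disjoint from $V(\sigma)$, and these terms give
\begin{equation*}
\bG\Ac'^*\Pi=\bG\Ac'^*-\bG\,\Pi\Ac'^*(1-\Pi).
\end{equation*}
An incompatible triple can be made compatible by removing an edge of $m$ in at most one way. That edge has multiplicity one and meets $V(\sigma)\setminus\{j\}$. Conversely, a compatible triple arises in this way from at most $qkd$ triples. Hence $\|\Pi\Ac'^*(1-\Pi)\|\le\sqrt{qk}$. By (F2), the correction composed with $\iota$ has norm at most $Ck(n+k)N^{-1/2}$.

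\smallskip
(e) The edge $I$ is a terminal edge of $\sigma$. It contains exactly $q-1$ odd vertices, so the parity condition holds. These terms give $\bG(A^{\rm lab})^*\Pi$. By (F2) and \eqref{eq:lab},
\begin{equation*}
\|\bG(A^{\rm lab})^*\Pi\iota-\bT A^*\|\le C(k+1)^2(n+k)N^{-1/2}.
\end{equation*}

\smallskip
In the two remaining cases, $I$ is a non-terminal edge of $\sigma$ or the edge of $m$ containing $j$. It has multiplicity one, and each triple has at most $k+1$ such edges.

\smallskip
(f) We have $|I\cap V(m')|\ge2$. This includes all non-terminal edges of $\sigma$. Given $m'$, there are at most $Cd(n+k)^2/N$ choices of $I$. By (F3), there are then at most $C(k+1)$ choices of the triple, since $V(\sigma)$ meets $I$. These terms have norm at most $C(k+1)(n+k)N^{-1/2}$.

\smallskip
(g) The edge $I$ is the edge of $m$ containing $j$, and $I\cap V(m')$ is a single vertex $j'$, of odd degree in $m'$. The intersection cannot be empty, by the parity condition. Note that $j\neq1$, since $j$ is a leaf of $m$ that lies in an edge.

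If $k=0$ and $j'$ is a leaf of $m'$, the terms give exactly $R$. If $k=0$ and $j'$ is not a leaf, it has degree at least three. If $k\ge1$, then $j'=j$ and $\sigma$ is a component of $m'$ that does not contain $1$. In the last two situations, $m'$ is reached from at most $Cd(k+1)\Dc(m')$ triples, and each triple contributes at most one term. Since $\Dc(m')\le\Dc(m)+C(k+1)$, the Cauchy--Schwarz inequality bounds these terms by $C(k+1)\|(\Dc(m)+1)^{1/2}\chi\|$.

\medskip
For fixed $k$, each class of terms sends different values of $n$ to orthogonal subspaces. Collecting (a)--(g) proves \eqref{eq:intertwine} and \eqref{eq:Z}.

\subsection{Proof of \eqref{eq:transfer} and \eqref{eq:short}}

A regular move followed by the grafting of $\beta\in\Tc_s$ at one of the $q-1$ new leaves is the grafting of $J\beta$ at the old leaf. That is,
\begin{equation*}
\bT(1\otimes B)R^*=\Gamma\big(|JB\Omega\rangle\langle\Omega|\big).
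\end{equation*}
The operator $\Lc'$ commutes with $1\otimes B$. Thus \eqref{eq:intertwine}, its adjoint and \eqref{eq:M} give
\begin{equation*}
[\Lc,\Gamma(B)]-\Gamma(\Mc B)=Z(1\otimes B)\bT^*-\bT(1\otimes B)Z^* .
\end{equation*}
Decompose $B$ into blocks $B_{kk'}$ according to the numbers of nodes. On trees with $k$ nodes, $\bT$ and $Z$ change $\Qc$ and $\Dc$ by at most $C(k+1)$. Splitting into joint eigenspaces of $\Qc$ and $\Dc$, and using \eqref{eq:Z} and the bound on $\bG$, we see that the block $B_{kk'}$ contributes at most
\begin{equation*}
C(k+1)^{C}(k'+1)^{C}\|B_{kk'}\|\,\|\varpi\varphi\| .
\end{equation*}
Since $\|B_{kk'}\|\le(k+1)^{-p}(k'+1)^{-p}|B|_p$, the sum converges for $p$ large enough. This proves \eqref{eq:transfer}.

Finally, let $\bT_0a:=\bT((e_0,1)\otimes a)$. On these vectors $\Lc'$ and $R$ vanish, and case (g) does not occur. Hence
\begin{equation*}
\|(\Lc\bT_0-\bT_0L)a\|\le CN^{-1/2}\|S^4a\| .
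\end{equation*}
As $\bT_0\Omega=e_0$, Duhamel's formula and Lemma \ref{lem:gronwall} give $\|O_t-\bT_0u_t\|\le Ce^{Ct}N^{-1/2}$. Moreover $\Sc\bT_0=\bT_0S$, and $1-CS^2/N\le\bT_0^*\bT_0\le1$ by (F1). Since $\|\Sc O_t\|+\|S^2u_t\|\le Ce^{Ct}$, the bound \eqref{eq:short} follows.\hfill$\square$

\end{document}
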